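\documentclass[]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\uom}{\underline{\omega}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
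\newtheorem{prop}[subsection]{Proposition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Kodaira Vanishing, Ramification, and the Different}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kodaira vanishing is shown to fail for smooth projective threefolds over
every ramified finite extension of $W(\bar\FF_p)$, however large $p$ may be.
In dimension less than $p-1$, the Akizuki-Kodaira-Nakano theorem is shown
to hold up to a power of the different.
\end{abstract}

\maketitle

Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$ in
characteristic $p\ge n$. If $X$ lifts modulo $p^2$, then
$H^i(X,\Omega^j_X\otimes L)=0$ for $i+j>n$ by the theorem of Deligne,
Illusie and Raynaud \cite{DI}. Arapura \cite{A} abstracted their mechanism
into the notion of a Frobenius split complex, and deduced a vanishing
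theorem for singular varieties in terms of Frobenius amplitude. Arguments
of this kind apply to almost all reductions of a variety of characteristic
zero, and one would like to know which reductions really have to be
excluded. Besides the small primes and those of bad reduction, the method
loses the primes at which the ring of definition is ramified. This last
restriction looks like an artifact, because much of integral $p$-adic Hodge
theory carries over to ramification index $e$ once $p$ is large compared
with $ne$ \cite{C,Mi}.

We show that the restriction is necessary. Let $R$ be any complete discrete
valuation ring of characteristic zero with residue field $\bar\FF_p$, and
let $\delta$ generate its different over $W(\bar \FF_p)$. If $R$ is
ramified, then for each $n\ge 2$ we construct a smooth projective
$R$-scheme $\cX$ of relative dimension $n$, with an ample line bundle
$\cL$, and surjections
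$$H^i(\cX,\Omega^j_{\cX/R}\otimes \cL)\twoheadrightarrow R/\delta$$
for all $i,j\le n$ with $i+j>n$, except $(i,j)=(n,n)$ and $(n-1,n)$
(theorem~\ref{thm:main}). So for every prime $p$, Kodaira vanishing fails
for a threefold over $W(\bar\FF_p)[\sqrt p]$ and for its special fibre, and
Akizuki-Nakano vanishing fails for a surface. In the opposite direction, if
$p>n+1$ we prove that $\delta^n$ kills all of these groups, for arbitrary
$R$, $\cX$ and $\cL$ (theorem~\ref{thm:van}). When $ne<p-1$, the two
excepted groups always vanish, so the example violates the vanishing
theorem in every bidegree where this is possible. In the same range, the
different is exactly the common annihilator of the Kodaira groups of all
threefolds.

Counterexamples to Kodaira vanishing in characteristic $p$ go back to
Raynaud \cite{R}. Totaro observed that it can also fail over some bases of
mixed characteristic (see \cite{Bh}, and compare \cite{T}). The point here
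is that the base is prescribed, and that $n$ and $e$ can stay fixed as $p$
grows. The closest earlier results concern the Hodge to de Rham spectral
sequence. It need not degenerate for ramified lifts, by examples of
W.~Lang \cite{La} and Li \cite{Li}, nor for unramified lifts of dimension
$p+1$, by Petrov \cite{P}. Li also proves degeneration in low degrees under
an additional lifting hypothesis. Recent sufficient conditions for
Akizuki-Nakano vanishing can be found in \cite{IY}.

After some preliminary lemmas, the second section proves the upper bound.
This uses prismatic cohomology and the Sen operator, and the examples do
not depend on it. The examples are multisections of the universal abelian
scheme over a compact ball quotient. The abelian scheme has
multiplication by a field ramified at $p$, and the unexpected cohomology
classes come from the action of a uniformizer on its de Rham cohomology.
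Reduzzi and Xiao \cite{RX} used such an action to define partial Hasse
invariants. Langer \cite{Lr} used Shimura varieties, at unramified primes,
as a source of line bundles whose positivity changes under reduction.

\section{Torsion coefficients and hypersurface sections}

Throughout, $k=\bar\FF_p$, $W=W(k)$, and $R$ is a complete discrete
valuation ring with residue field $k$ and fraction field $K$ of
characteristic zero. Thus $R=W[\pi]$, where the uniformizer $\pi$ is a root
of an Eisenstein polynomial $g$ of degree $e$. The different is generated
by $\delta=g'(\pi)$. It is divisible by $\pi^{e-1}$, and it is a unit if
$e=1$. Schemes and sheaves over $R$ are denoted by script letters, and
their reductions modulo $\pi$ by the corresponding roman letters.
Dimensions and differentials are relative to $R$ unless another base is
indicated. We use the same symbol for a line bundle and its pullbacks.

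Let $\cX$ be a smooth projective $R$-scheme of pure dimension $n$. For any
line bundle $\cL$ on $\cX$, put
$$M^{ij}(\cX,\cL)=H^i(\cX,\Omega^j_\cX\otimes\cL^{-1}\otimes_R K/R).$$

\begin{lemma}\label{lemma:basic}
\begin{enumerate}
\item[]
\item $M^{ij}(\cX,\cL)\cong
\Hom_R(H^{n-i}(\cX,\Omega_\cX^{n-j}\otimes \cL),K/R)$.
\item If $\cN$ is a vector bundle on $\cX$ with $H^i(X,N)=0$, then
$H^i(\cX,\cN\otimes_R S)=0$ for every torsion $R$-module $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Grothendieck duality, the perfect complexes
$R\Gamma(\Omega^j_\cX\otimes\cL^{-1})$ and
$R\Gamma(\Omega_\cX^{n-j}\otimes\cL)[n]$ are dual over $R$. Since $K/R$ is
injective, (1) follows. For (2), use induction on the length of $S$ and
pass to the direct limit.
\end{proof}

The next lemma is the usual Lefschetz theorem for hypersurfaces of high
degree.

\begin{lemma}\label{lemma:lef}
Fix $\cL$ and an ample line bundle $\OO(1)$ on $\cX$. If $m\gg0$ and
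$\cZ\in|\OO(m)|$ is smooth over $R$, then the restriction
$M^{ij}(\cX,\cL)\to M^{ij}(\cZ,\cL)$ is injective for $i+j<n$.
\end{lemma}

\begin{proof}
Write $h^i(\cN)=H^i(\cX,\cN\otimes\cL^{-1}\otimes K/R)$. Short exact
sequences of $R$-flat sheaves give long exact sequences of these groups.
By Serre duality, Serre vanishing and lemma~\ref{lemma:basic}(2), we can
take $m$ so large that $h^i(\Omega_\cX^j(-s\cZ))=0$ for $i<n$, $s\ge 1$ and
all $j$. Then $h^i(\Omega^j_\cX(-s\cZ)|_\cZ)=0$ for $i<n-1$ and $s\ge1$.
The sequences
$$0\to \Omega_\cZ^{j-1}(-\cZ)\to\Omega^j_\cX|_\cZ\to\Omega_\cZ^j\to 0$$
and induction on $j$ now give $h^i(\Omega^j_\cZ(-s\cZ))=0$ for $i+j<n-1$
and $s\ge 1$. The restriction map is the composite
$$h^i(\Omega^j_\cX)\to h^i(\Omega^j_\cX|_\cZ)\to h^i(\Omega^j_\cZ).$$
The two kernels are quotients of $h^i(\Omega^j_\cX(-\cZ))$ and
$h^i(\Omega_\cZ^{j-1}(-\cZ))$, which vanish when $i+j<n$.
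\end{proof}

This allows us to trade a semiample line bundle for an ample one. The
finiteness argument below is borrowed from \cite{KV}.

\begin{lemma}\label{lemma:cut}
Let $\cY\to\cB$ be a smooth morphism of connected smooth projective
$R$-schemes, with $\dim\cB=n\ge 2$. Let $\cL$ be ample on $\cB$. Then there
is a connected closed subscheme $\cX\subseteq \cY$, smooth of dimension $n$
over $R$, such that $\cL$ is ample on $\cX$ and
$M^{ij}(\cY,\cL)\to M^{ij}(\cX,\cL)$ is injective for $i+j\le n$.
\end{lemma}

\begin{proof}
Suppose that $\cY_s\subseteq\cY$ is closed, connected and smooth of
dimension $n+s$, and that the fibres of $Y_s\to B$ have dimension at most
$s$. We can start with $\cY$ itself. If $s\ge 1$, embed $\cY_s$ in a
projective space, and choose $m\ge n$ large enough for
lemma~\ref{lemma:lef}. Consider the closed set of pairs $(b,H)$, where
$b\in B$ and $H$ is a hypersurface of degree $m$ over $k$ meeting the fibre
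over $b$ in dimension $s$. For a fixed closed point $b$, such an $H$ must
contain one of finitely many varieties of positive dimension, and each of
them imposes at least $m+1>n$ conditions. So a general $H$ occurs in no
such pair. By Bertini's theorem it also meets $Y_s$ in a smooth connected
variety. Any lift of its equation to $R$ cuts out a suitable $\cY_{s-1}$.

Take $\cX=\cY_0$. The injectivity follows from lemma~\ref{lemma:lef}. As
$X\to B$ is finite, $L$ is ample on $X$, and therefore $\cL$ is ample on
$\cX$.
\end{proof}

\section{Vanishing up to the different}

Let $\fS=W[[u]]$, with the Frobenius lift $\varphi(u)=u^p$, and identify
$R$ with $\fS/g(u)$. For a smooth projective $R$-scheme $\cY$ of dimension
$n$, let $P$ be the prismatic cohomology of its $p$-adic completion
relative to $(\fS,(g))$. This is a perfect complex of $\fS$-modules,
functorial in $\cY$, with a natural map $\Phi:\varphi^*P\to P$. Tensor
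products of complexes are derived. We need the following properties.

\begin{enumerate}
\item[(P1)] There is a map $\Psi:P\to\varphi^*P$ with $\Psi\Phi=g^n$
\cite[15.5]{BS}.
\item[(P2)] After extending scalars to a suitable field containing
$k((u))$, the space $H^m(P\otimes_\fS k((u)))$ becomes naturally isomorphic
to the scalar extension of $H^m_{et}(\cY_{\bar K},\FF_p)$
\cite[1.8, 1.9]{BS}.
\item[(P3)] The complex $\bar P=P\otimes_\fS R$ has a natural finite
increasing filtration with graded pieces $R\Gamma(\cY,\Omega^j_\cY)[-j]$,
$0\le j\le n$ \cite[1.8]{BS}.
\item[(P4)] The filtered complex $\bar P$ has an $R$-linear endomorphism,
the Sen operator, which acts on the $j$th graded piece as $-j\delta$.
\end{enumerate}

To see (P4), note that the filtration in (P3) commutes with base change of
prisms. Hence it comes from a filtered perfect complex on the Hodge-Tate
stack of $R$ \cite[8.15]{BL}, whose graded pieces are
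$R\Gamma(\cY,\Omega^j_\cY)[-j]\otimes_R\OO\{-j\}$. Complexes on this stack
carry a functorial Sen operator. It satisfies the Leibniz rule, and it acts
on the Breuil-Kisin twist $\OO\{j\}$ as $jg'(\pi)$ \cite[\S 2.2]{AHL}.

For the rest of this section we assume that $p>n+1$, and we set
$$c=\left\lfloor \frac{ne}{p-1}\right\rfloor,\qquad
\nu(i,j)=j+\max(i-1,0).$$
Note that $c<e$, so $\pi^c$ divides $\delta$. If a finite group $G$ of
order prime to $p$ acts on $\cY$, a prime will indicate the summand cut out
by the idempotent $1-|G|^{-1}\sum_{\gamma\in G}\gamma$.

\begin{prop}\label{prop:sen}
Suppose that $G$ acts trivially on $H^m_{et}(\cY_{\bar K},\FF_p)$ for
$m<n$. Then $\pi^c\delta^{\nu(i,j)}$ kills
$H^i(\cY,\Omega^j_\cY\otimes K/R)'$ for $i+j<n$.
\end{prop}

\begin{proof}
We first bound the torsion by a standard argument (compare \cite{Mi}). Let
$C=P'\otimes_\fS k[[u]]$. Let $S$ be the torsion submodule of some
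$H^m(C)$, and let $(u^s)$ be its annihilator. Since $\varphi$ is flat on
$k[[u]]$ and $g\equiv u^e$ modulo $p$, (P1) gives a map $\varphi^*S\to S$
whose kernel is killed by $u^{ne}$. The annihilator of $\varphi^*S$ is
$(u^{ps})$. Therefore $ps\le s+ne$, which means that $s\le c$.

By (P2), $H^m(C)$ is torsion for $m<n$. Since $C$ is the direct sum of its
shifted cohomology modules, $u^c$ kills $H^m(C\otimes k[u]/u^e)$ for $m<n$.
But $k[u]/u^e=\fS/(p,g)=R/p$, so this group is
$H^m(\bar P'\otimes R/p)$. It surjects onto the $\pi^e$-torsion of
$H^m(\bar P'\otimes K/R)$. As $c<e$, we conclude that $\pi^c$ kills
$H^m(\bar P'\otimes K/R)$ for $m<n$.

Now (P3) gives a $G$-equivariant spectral sequence
$$E_2^{ij}=H^i(\cY,\Omega_\cY^j\otimes K/R)\Rightarrow
H^{i+j}(\bar P\otimes K/R).$$
The differential $d_r:E_r^{ij}\to E_r^{i+r,j-r+1}$ commutes with the Sen
operator, so $(r-1)\delta d_r=0$. It can be nonzero only if
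$1\le r-1\le n<p$, and hence $\delta d_r=0$ for all $r$. At most $j$
nonzero differentials leave the position $(i,j)$, and at most
$\max(i-1,0)$ arrive there. So $(E_2^{ij})'$ has a filtration in which one
quotient is $(E_\infty^{ij})'$ and the others, at most $\nu(i,j)$ in
number, are killed by $\delta$. We have seen that $\pi^c$ kills
$(E_\infty^{ij})'$ when $i+j<n$.
\end{proof}

\begin{thm}\label{thm:van}
Let $\cX$ be a smooth projective $R$-scheme of dimension $n<p-1$, and let
$\cL$ be ample. Then $\pi^c\delta^{\nu(i,j)}$ kills $M^{ij}(\cX,\cL)$ for
$i+j<n$. In particular,
$$\delta^n\, H^i(\cX,\Omega_\cX^j\otimes\cL)=0\quad\text{for } i+j>n.$$
\end{thm}

\begin{proof}
We use a cyclic cover in the manner of \cite{EV}. Choose $m\gg 0$ prime to
$p$, and a divisor $\cZ\in|\cL^m|$ which is smooth over $R$. Let
$\rho:\cY\to\cX$ be the cyclic cover of degree $m$ branched along $\cZ$,
with group $G=\mu_m(R)$. Then $\cY$ is smooth over $R$. The ramification
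divisor is fixed pointwise by $G$, and its complement is smooth and affine.
So the \'etale cohomology of $\cY_{\bar K}$ injects into that of this
divisor in degrees less than $n$, and proposition~\ref{prop:sen} applies.

Locally $\cY$ is given by $w^m=x$, where $x$ is an equation of $\cZ$. The
eigensheaf of $\rho_*\Omega^j_\cY$ for the character of $w$ is
$w\,\Omega^j_\cX(\log\cZ)$, which is globally
$\Omega^j_\cX(\log \cZ)\otimes\cL^{-1}$. If $\alpha$ is a regular form on
$\cX$, then
$$d(w\alpha)=w\left(\frac 1m\frac{dx}{x}\wedge\alpha+d\alpha\right).$$
Consequently the composite of $R$-linear maps
$$\Omega^j_\cX\otimes\cL^{-1}\to\Omega^j_\cX(\log\cZ)\otimes\cL^{-1}
\stackrel{d}{\to}\Omega^{j+1}_\cX(\log\cZ)\otimes\cL^{-1}
\stackrel{res}{\longrightarrow}\Omega^j_\cZ\otimes\cL^{-1}$$
is a unit times restriction. By lemma~\ref{lemma:lef}, the first arrow
embeds $M^{ij}(\cX,\cL)$ into $H^i(\cY,\Omega^j_\cY\otimes K/R)'$ for
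$i+j<n$. This proves the first statement. The second follows from
lemma~\ref{lemma:basic}(1), because $\nu(i,j)\le n-1$ and $\pi^c$ divides
$\delta$.
\end{proof}

\section{A unitary moduli scheme}

From now on $p$ is arbitrary, $e\ge2$ and $n\ge 2$. The scheme constructed
in this section is an integral model of a unitary Shimura variety. It is
similar to the models of \cite{HT}, except that the relevant factor of the
$p$-divisible group has dimension $n$ instead of $1$. Since $p$ is
ramified, we check the properties that we need.

The union of the rings $W(\FF_q)$ is dense in $W$. By Hensel's lemma, we
can therefore perturb $g$ and $\pi$ so that $g$ has coefficients in
$W(\FF_q)$ for some $q=p^f$. Then $\fo=W(\FF_q)[\pi]\subset R$ is the ring
of integers of an extension of $\Q_p$ of degree $d=ef\ge 2$. Weak
approximation and Krasner's lemma provide a totally real field $F_0$ with
$\OO_{F_0}\otimes\Z_p\cong\fo$. Choose an imaginary quadratic field
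$\Q(\sqrt\Delta)$, of discriminant $\Delta$, in which $p$ splits. Put
$F=F_0(\sqrt\Delta)$. Then
$$\OO_F\otimes\Z_p=\fo\times\fo,$$
and complex conjugation exchanges the factors. Any module over this ring is
the sum of two $\fo$-modules, which we mark by $+$ and $-$.

For an abelian scheme $a:\cA\to S$, we have the Hodge sequence
$$0\to\uom\to\cH\to R^1a_*\OO_\cA\to 0,$$
where $\uom=a_*\Omega^1_{\cA/S}$ and $\cH=H^1_{dR}(\cA/S)$. Consider the
following data over an $R$-scheme $S$:
\begin{enumerate}
\item an abelian scheme $\cA$ of relative dimension $d(n+1)$, with a level
$\ell$ structure for a fixed large $\ell$ prime to $p$;
\item a polarization of a fixed degree prime to $p$;
\item an action $\OO_F\to\End(\cA)$ on which the Rosati involution induces
complex conjugation.
\end{enumerate}
We impose the condition
\begin{enumerate}
\item[($*$)] $\cQ=(R^1a_*\OO_\cA)^+$ has rank $n$, and $\fo$ acts on it
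through $\fo\subset R\to\OO_S$.
\end{enumerate}
The polarization identifies $\cQ$ with $\Lie(\cA)^-$. It also makes $\cH^+$
and $\cH^-$ into isotropic subbundles which are dual to each other.

The data (1) and (2) have a quasi-projective fine moduli scheme
\cite[chap.~7]{MFK}. Adding (3) gives a scheme which is finite over it, by
the argument of \cite[\S5]{Ko}; this step does not require $p$ to be
unramified in $F$. The condition $(*)$ defines a closed subscheme, which we
call $\cM$.

\begin{prop}\label{prop:moduli}
The scheme $\cM$ is projective and smooth of dimension $n$ over $R$. It is
nonempty for a suitable choice of the degree in (2).
\end{prop}

\begin{proof}
We verify properness by the valuative criterion. Take a point of $\cM$ over
the fraction field of a discrete valuation ring over $R$. After a finite
extension, the abelian variety extends to a semiabelian scheme with an
action of $\OO_F$. The ring $\fo$ acts on the $-$ part of its Lie algebra
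through the structure map, because it does so generically. Let $\kappa$ be
an algebraic closure of the residue field, and let $\Gamma$ be the
cocharacter group of the maximal torus of the fibre over $\kappa$. This is
a projective $\OO_F$-module, of rank $r$ say. The Lie algebra of the torus
is $\Gamma\otimes\kappa$, so its $-$ part is free of rank $r$ over
$\fo\otimes_{\Z_p}\kappa$. This algebra has dimension $d\ge2$, and yet it
acts through its quotient $\kappa$. Hence $r=0$. So the reduction is good,
and all the data extend.

By properness, it suffices to prove smoothness at a $k$-point $A$. The
module $H^1_{cris}(A/W)^+$ has rank $d(n+1)$ over $W$. It is torsion free
over $\fo\otimes_{\Z_p} W$, which is a product of $f$ discrete valuation
rings. Frobenius is injective and permutes the corresponding summands
cyclically, so they have equal ranks. Thus the module is free of rank $n+1$
over $\fo\otimes W$.

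Let $S\subset S'$ be a square zero thickening of local Artin schemes over
$R$, and suppose that we are given a deformation of $A$ in $\cM(S)$. Let
$\cH_{S'}$ be the value of its Dieudonn\'e crystal on $S'$. By Nakayama's
lemma and a comparison of ranks, $\cH^+_{S'}$ is free of rank $n+1$ over
$\fo\otimes\OO_{S'}$. By the theorems of Serre-Tate and
Grothendieck-Messing \cite{Me}, lifting the data (1)--(3) amounts to
lifting $\uom$ to an $\OO_F$-stable isotropic subbundle of $\cH_{S'}$. The
$-$ part of such a lift is the annihilator of the $+$ part. So we only have
to lift $\cQ$ to an $\fo$-equivariant quotient bundle of $\cH^+_{S'}$. Put
$$J=\ker(\fo\otimes_{\Z_p}R\to R).$$
Condition $(*)$ says that this quotient factors through
$\cH_{S'}^+/J\cH_{S'}^+$, which is free of rank $n+1$ over $\OO_{S'}$. This
is the lifting problem for a point of $\mathbb P^n$. It is unobstructed,
and its tangent space has dimension $n$.

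Finally we produce a $\bar K$-point. The embeddings $F\to\bar K$ fall into
a $+$ class and a $-$ class, which are conjugate. Let $\tau^\pm$ be the two
that induce the inclusion $\fo\subset R$. Let $\Sigma_0$ be the $+$ class,
and let $\Sigma_1$ be obtained from it by replacing $\tau^+$ with $\tau^-$.
Both are CM types. Fix an embedding of $\bar\Q\subset\bar K$ into $\C$, and
let $A_i$ be the abelian variety over $\bar\Q$ with complex points
$\C^{\Sigma_i}/\OO_F$. It is polarized by
$Tr_{F/\Q}(\xi\sqrt\Delta\,x\bar y)$, provided that $\xi\in F_0$ has
certain signs at the real places and the form is integral. We can choose
such a $\xi$ which generates the inverse different of $\fo$. The
polarization then has degree prime to $p$. Now $A_0\times A_1^n$, with the
product polarization, satisfies $(*)$.
\end{proof}

Let $\cB$ be a connected component of $\cM$, and let $a:\cA\to\cB$ be the
universal abelian scheme. Since $k$ is algebraically closed, the fibres of
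$\cB$ over $R$ are geometrically connected. Put $\cD=\cH^+$ and
$\cG=\uom^+$, so that $\cQ=\cD/\cG$. As in the last proof, $\cD$ is locally
free of rank $n+1$ over $\fo\otimes\OO_\cB$. Condition $(*)$ says that
$J\cD\subseteq\cG$. Setting $\cE=\cD/J\cD$ and $\cL=\cG/J\cD$, we obtain an
exact sequence
\begin{equation}\label{eq:LEQ}
0\to\cL\to\cE\to\cQ\to0
\end{equation}
of vector bundles of ranks $1$, $n+1$ and $n$.

\begin{lemma}\label{lemma:ample}
The line bundle $\cL$ is ample.
\end{lemma}

\begin{proof}
The bundle $\det\uom$ is ample on the moduli scheme of polarized abelian
varieties (\cite[chap.~IX]{MB}, \cite[chap.~V]{FC}), and hence on $\cB$.
Since $\uom^-\cong\cQ^\vee$,
$$\det\uom\cong\det\cD\otimes(\det\cQ)^{-2}\cong
\cL^2\otimes\cN,\qquad \cN=\det\cD\otimes(\det\cE)^{-2}.$$
The Gauss-Manin connection commutes with $\OO_F\otimes R$, so it induces
connections on $\cD$ and $\cE$. Therefore $\cN$ is numerically trivial on
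the generic fibre. For an ample class $h$ on $\cB$, the numbers
$c_1(\cN)h^{n-1}$ and $c_1(\cN)^2h^{n-2}$ then vanish on both fibres. By
the Hodge index theorem, $N$ is numerically trivial on $B$. Thus $L$ is
ample, and so is $\cL$.
\end{proof}

\section{Multiplication by the uniformizer}

Write $T$ for the element $\pi\otimes1$ of $\fo\otimes_{\Z_p}R$, and
$\sigma$ for the Frobenius of $W(\FF_q)$. Then
$$\fo\otimes_{\Z_p}R=\prod_{i\in\Z/f}R[T]/\sigma^i(g),$$
where $W(\FF_q)\subset\fo$ acts on the $i$th factor through $\sigma^i$.
Accordingly $\cD=\bigoplus\cD_i$ and $\cG=\bigoplus\cG_i$. Factor
$$g(T)=t\,h,\qquad t=T-\pi.$$
The polynomial $h$ is monic of degree $e-1$, and $h\equiv\delta$ modulo
$t$. In this notation,
$$\cG_i=\cD_i\ \ (i\ne0),\qquad \cE=\cD_0/t\cD_0,\qquad
\cL=\cG_0/t\cD_0,\qquad \cQ=\cD_0/\cG_0.$$
Each of the two factors of $g$ produces a cohomology class on $\cA$. We
start with $h$.

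\begin{prop}\label{prop:01}
$M^{01}(\cA,\cL)$ contains a copy of $R/\delta$.
\end{prop}

\begin{proof}
Multiplication by $h$ kills $t\cD_0$, so it defines a map $\cE\to\cD_0$.
This is the inclusion of a subbundle, because $h$ is part of an $R$-basis
of $R[T]/g$. It restricts to a subbundle inclusion
$\mu:\cL\to\cG_0\subset\uom$, with image $h\cG_0$.

Now reduce everything modulo $\delta$. The sheaves $R^ia_*\OO_\cA$ are
locally free and commute with base change. The sequence
$0\to a^*\Omega^1_\cB\to\Omega^1_\cA\to a^*\uom\to0$ therefore gives an
exact sequence
$$0\to\Omega^1_\cB/\delta\to a_*(\Omega^1_\cA/\delta)\to\uom/\delta
\stackrel{\theta}{\to}(R^1a_*\OO_\cA\otimes\Omega^1_\cB)/\delta.$$
The zero section splits the first arrow, so $\ker\theta$ is a direct
summand of $a_*(\Omega^1_\cA/\delta)$. The Kodaira-Spencer map $\theta$ is
linear over $\OO_\cB$ and commutes with endomorphisms of $\cA$. It thus
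carries $\cG_0/\delta$ into $(\cQ\otimes\Omega^1_\cB)/\delta$. Since $h$
acts on $\cQ$ as $\delta$, a local section $x$ of $\cG_0/\delta$ satisfies
$$\theta(hx)=h\theta(x)=\delta\theta(x)=0.$$
Hence $\mu$ embeds $\cL/\delta$ into $\ker\theta$. This gives a section of
$\Omega^1_\cA\otimes\cL^{-1}\otimes R/\delta$ whose annihilator in $R$ is
exactly $(\delta)$. To finish, embed $R/\delta$ in $K/R$.
\end{proof}

For the second class, we use $t$ to reassemble the ends of \eqref{eq:LEQ}
in the opposite order. Put $\cV=\cG_0/(t,\delta)\cG_0$.

\begin{lemma}\label{lemma:V}
Multiplication by $t$ and the projection $\cG_0\to\cL$ give an exact
sequence
\begin{equation}\label{eq:QVL}
0\to\cQ/\delta\to\cV\to\cL/\delta\to0
\end{equation}
of locally free $\OO_\cB/\delta$-modules.
\end{lemma}

\begin{proof}
Multiplication by $t$ maps $\cD_0$ to $\cG_0$, so it induces a map
$\cQ\to\cV$. We check exactness in the local ring at a point of $B$. Let
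$\Lambda=\OO_\cB[T]/g$. Choose a basis of $\cE$ whose first element
generates $\cL$. Since $t$ is nilpotent modulo $\pi$, this lifts to a
$\Lambda$-basis $x_0,\ldots,x_n$ of $\cD_0$. Then
$$\cG_0=\Lambda x_0\oplus t\Lambda x_1\oplus\cdots\oplus t\Lambda x_n.$$
We have $t\Lambda\cong\Lambda/h$, and
$\Lambda/(h,t,\delta)=\Lambda/(t,\delta)=\OO_\cB/\delta$. So $\cV$ is free
over $\OO_\cB/\delta$ with basis $x_0,tx_1,\ldots,tx_n$, and the lemma
follows.
\end{proof}

Since $e\ge2$, $\pi$ divides $\delta$. Thus \eqref{eq:QVL} restricts to an
exact sequence
$$0\to Q\to V\to L\to 0$$
on $B$, where $V=G_0/TG_0$ is locally free of rank $n+1$. Let $Fr$ denote
the absolute Frobenius of $B$.

\begin{lemma}\label{lemma:frob}
$E\cong Fr^{f*}V$.
\end{lemma}

\begin{proof}
The Verschiebung of $A/B$ induces an $\OO_F$-linear map $H\to Fr^*H$, whose
image is $Fr^*\uom$. On fibres over closed points this is a theorem of Oda
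\cite{O}, and it follows over $B$ because $B$ is reduced. The ring
$W(\FF_q)$ acts on $Fr^*D_i$ through $\sigma^{i+1}$. So we get surjections
$D_{i+1}\to Fr^*G_i$ commuting with $T$, and hence surjections
$$D_{i+1}/TD_{i+1}\to Fr^*(G_i/TG_i).$$
Here $G_i/TG_i$ is $V$ if $i=0$, and it is $D_i/TD_i$ otherwise. In either
case both sides are locally free of rank $n+1$, so the map is an
isomorphism. Composing these isomorphisms for $i=f-1,\ldots,0$ identifies
$E=D_0/TD_0$ with $Fr^{f*}V$.
\end{proof}

\begin{lemma}\label{lemma:nosec}
$H^0(B,V\otimes L^{-m})=0$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Suppose that there is a nonzero map $L^m\to V$. By lemma~\ref{lemma:frob},
its pullback under $Fr^f$ is a nonzero map $L^{qm}\to E$. This cannot
factor through $L$, because $L$ is ample and $qm>1$. Therefore the
composite
$$L^{qm}\to E\to Q\hookrightarrow V$$
is nonzero. Repeating the argument, we find that $V\otimes L^{-q^sm}$ has
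a nonzero section for every $s$. This is impossible when $s\gg0$.
\end{proof}

\begin{prop}\label{prop:20}
$M^{20}(\cA,\cL)$ contains a copy of $R/\delta$.
\end{prop}

\begin{proof}
For a torsion $R$-module $S$, put
$h^i(S)=H^i(\cB,\cQ\otimes\cL^{-1}\otimes S)$. Since $Q\subset V$,
lemmas~\ref{lemma:nosec} and \ref{lemma:basic}(2) show that $h^0(S)=0$ for
all $S$. Consequently $h^1$ preserves injections.

Let $\epsilon\in h^1(R/\delta)$ be the class of \eqref{eq:QVL}. Its image
in $h^1(k)$ is nonzero, since a splitting $L\to V$ would contradict
lemma~\ref{lemma:nosec}. Multiplication by $\delta/\pi$ on $R/\delta$ is
the composite of the projection $R/\delta\to k$ with an injection
$k\to R/\delta$. Hence $(\delta/\pi)\epsilon\ne0$. So $\epsilon$ generates
a copy of $R/\delta$ in $h^1(R/\delta)\subseteq h^1(K/R)$.

It remains to embed $h^1(K/R)$ in $M^{20}(\cA,\cL)$. The zero section gives
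a splitting $Ra_*\OO_\cA=\OO_\cB\oplus\tau_{\ge1}Ra_*\OO_\cA$. The
cohomology sheaves of the second summand are locally free, and the lowest
is $R^1a_*\OO_\cA$. By the projection formula,
$$H^1(\cB,R^1a_*\OO_\cA\otimes\cL^{-1}\otimes K/R)\subseteq
H^2(\cA,\cL^{-1}\otimes K/R).$$
Finally, $\cQ$ is a direct summand of $R^1a_*\OO_\cA$.
\end{proof}

\section{Failure of vanishing}

We can now assemble the example.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $R$ be ramified, and let $n\ge2$. There is a
smooth projective $R$-scheme $\cX$ of dimension $n$, with geometrically
connected fibres, and an ample line bundle $\cL$ on it with the following
property. For all $i,j\ge0$ such that $i+j<n$ and
$(i,j)\notin\{(0,0),(1,0)\}$, the module
$H^{n-i}(\cX,\Omega_\cX^{n-j}\otimes\cL)$ surjects onto $R/\delta$, and
$$H^i(X,\Omega_X^j\otimes L^{-1})\ne0.$$
\end{thm}

\begin{proof}
Choose an elliptic curve $\cC$ over $R$, and let $\cY=\cA\times_R\cC^n$.
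The modules $H^r(\cC^n,\Omega^s)$ are free, and they are nonzero for
$0\le r,s\le n$. By the K\"unneth formula, $M^{ij}(\cA,\cL)$ is therefore a
direct summand of $M^{i+r,j+s}(\cY,\cL)$ for such $r$ and $s$. Every pair
$(i,j)$ in the statement has $j\ge1$ or $i\ge2$. So
propositions~\ref{prop:01} and \ref{prop:20} show that $M^{ij}(\cY,\cL)$
contains a copy of $R/\delta$.

By lemma~\ref{lemma:ample}, we can apply lemma~\ref{lemma:cut} to
$\cY\to\cB$. This gives a scheme $\cX$ on which $\cL$ is ample, such that
each of these $M^{ij}(\cX,\cL)$ has an element with annihilator $(\delta)$.
By lemma~\ref{lemma:basic}(1), such an element is a homomorphism from
$H^{n-i}(\cX,\Omega_\cX^{n-j}\otimes\cL)$ onto $\delta^{-1}R/R$. The
assertion about $X$ follows from lemma~\ref{lemma:basic}(2).
\end{proof}

The two exceptions cannot be removed. The group $H^0(X,L^{-1})$ is always
zero. If $ne<p-1$, then theorem~\ref{thm:van} gives $M^{00}=M^{10}=0$ for
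every $(\cX,\cL)$, and this forces $H^1(X,L^{-1})=0$.

\begin{cor}
Let $R$ be arbitrary and $p\ge n\ge3$. Kodaira vanishing holds on the
special fibre of every polarized smooth projective $R$-scheme of dimension
$n$ if and only if $R=W$. The same is true of Akizuki-Nakano vanishing for
$p\ge n\ge 2$.
\end{cor}

\begin{proof}
If $R=W$, apply \cite[2.8]{DI}. Otherwise use the theorem with
$(i,j)=(2,0)$ or $(0,1)$.
\end{proof}

An ample line bundle has Frobenius amplitude zero. In view of
\cite[\S3]{A}, the de Rham complex of the variety $X$ in
theorem~\ref{thm:main} is thus not Frobenius split, although $(X,L)$ lifts
to characteristic zero. The extension theorem for adjoint sections fails as
well.

\begin{cor}
If $n\ge3$ and $(\cX,\cL)$ is as in theorem~\ref{thm:main}, then
$H^0(\cX,\Omega^n_\cX\otimes\cL)\to H^0(X,\Omega^n_X\otimes L)$ is not
surjective.
\end{cor}

\begin{proof}
The cokernel is the $\pi$-torsion of $H^1(\cX,\Omega^n_\cX\otimes\cL)$.
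This module is nonzero by the theorem, and it is torsion by Kodaira
vanishing over $K$.
\end{proof}

Taking cones, we see that the local vanishing theorems which underlie the
theory of the Du Bois complex are also lost over a ramified base.

\begin{cor}
If $R$ is ramified and $n\ge2$, there is a resolution $\rho:\tilde C\to C$
of an isolated singularity of dimension $n+1$ over $k$, with smooth
exceptional divisor $X$, which lifts to $R$ together with $X$ and satisfies
$R^n\rho_*\Omega^n_{\tilde C}(\log X)(-X)\ne0$. If $n\ge3$, then also
$R^1\rho_*\Omega_{\tilde C}^{n+1}\ne0$. So the vanishing theorems of
Steenbrink and of Grauert-Riemenschneider fail.
\end{cor}

\begin{proof}
With $(\cX,\cL)$ as in theorem~\ref{thm:main}, let $\rho$ be the special
fibre of
$$\Spec_\cX\bigoplus_{m\ge0}\cL^m\to\Spec\bigoplus_{m\ge0}H^0(\cX,\cL^m).$$
The target is affine, so we may compute global cohomology. We have
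$\OO_{\tilde C}(-X)=L$, and $\Omega^n_{\tilde C}(\log X)$ is an extension
of the pullback of $\Omega_X^{n-1}$ by that of $\Omega^n_X$. Hence
$H^n(\tilde C,\Omega^n_{\tilde C}(\log X)(-X))$ surjects onto
$\bigoplus_{m\ge1}H^n(X,\Omega^{n-1}_X\otimes L^m)$. Likewise
$H^1(\tilde C,\Omega_{\tilde C}^{n+1})=
\bigoplus_{m\ge1}H^1(X,\Omega_X^n\otimes L^m)$. In both cases the term with
$m=1$ is nonzero, by the theorem and Serre duality.
\end{proof}

Finally, the two theorems together measure the failure of Kodaira vanishing
for threefolds.

\begin{cor}
For arbitrary $R$, let $\mathfrak a\subseteq R$ be the ideal of elements
which kill $H^i(\cX,\Omega^3_\cX\otimes\cL)$ for all $i>0$, all smooth
projective $R$-schemes $\cX$ of dimension three, and all ample $\cL$. Then
$\mathfrak a\subseteq(\delta)$. If $p\ge5$, then $\delta^2\in\mathfrak a$.
If $3e<p-1$, then $\mathfrak a=(\delta)$. For a fixed $p$, no power of $p$
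lies in $\mathfrak a$ for every $R$.
\end{cor}

\begin{proof}
The first inclusion is trivial if $e=1$, and otherwise it follows from
theorem~\ref{thm:main}. If $p\ge5$, then $\pi^c\delta\in\mathfrak a$ by
theorem~\ref{thm:van} and lemma~\ref{lemma:basic}(1), and $c=0$ when
$3e<p-1$. For the last statement, note that the different of
$W[p^{1/p^s}]$ is divisible by $p^s$.
\end{proof}

When $R=W$, theorem~\ref{thm:van} is contained in the theorem of Deligne,
Illusie and Raynaud \cite{DI}. We have not determined the best exponent of
$\delta$ in that theorem for general $i$ and $j$.

\begin{thebibliography}{ABCD}

\bibitem[AHL]{AHL} J. Ansch\"utz, B. Heuer, A.-C. Le Bras,
{\em v-vector bundles on $p$-adic fields and Sen theory via the Hodge-Tate
stack}, arXiv:2211.08470

\bibitem[A]{A} D. Arapura, {\em Frobenius amplitude, ultraproducts, and
vanishing on singular spaces}, Illinois J. Math. 55 (2011)

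\bibitem[Bh]{Bh} B. Bhatt, {\em Cohen-Macaulayness of absolute integral
closures}, arXiv:2008.08070

\bibitem[BL]{BL} B. Bhatt, J. Lurie, {\em The prismatization of $p$-adic
formal schemes}, arXiv:2201.06124

\bibitem[BS]{BS} B. Bhatt, P. Scholze, {\em Prisms and prismatic
cohomology}, Ann. of Math. 196 (2022)

\bibitem[C]{C} X. Caruso, {\em Conjecture de l'inertie mod\'er\'ee de
Serre}, Invent. Math. 171 (2008)

\bibitem[DI]{DI} P. Deligne, L. Illusie, {\em Rel\`evements modulo $p^2$ et
d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987)

\bibitem[EV]{EV} H. Esnault, E. Viehweg, {\em Lectures on vanishing
theorems}, Birkh\"auser (1992)

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, {\em Degeneration of abelian
varieties}, Springer-Verlag (1990)

\bibitem[HT]{HT} M. Harris, R. Taylor, {\em The geometry and cohomology of
some simple Shimura varieties}, Ann. of Math. Studies 151 (2001)

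\bibitem[IY]{IY} R. Ishizuka, S. Yoshikawa, {\em Hodge-Tate splitting and
Akizuki-Nakano vanishing in positive characteristic}, arXiv:2609.00567

\bibitem[Ko]{Ko} R. Kottwitz, {\em Points on some Shimura varieties over
finite fields}, J. Amer. Math. Soc. 5 (1992)

\bibitem[KV]{KV} A. Kresch, A. Vistoli, {\em On coverings of
Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London
Math. Soc. 36 (2004)

\bibitem[La]{La} W. Lang, {\em Examples of liftings of surfaces and a
problem in de Rham cohomology}, Compositio Math. 97 (1995)

\bibitem[Lr]{Lr} A. Langer, {\em Generic positivity and foliations in
positive characteristic}, Adv. Math. 277 (2015)

\bibitem[Li]{Li} S. Li, {\em Integral $p$-adic Hodge filtrations in low
dimension and ramification}, J. Eur. Math. Soc. 24 (2022)

\bibitem[Me]{Me} W. Messing, {\em The crystals associated to Barsotti-Tate
groups}, Lect. Notes Math. 264, Springer-Verlag (1972)

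\bibitem[Mi]{Mi} Y. Min, {\em Integral $p$-adic Hodge theory of formal
schemes in low ramification}, arXiv:2004.04436

\bibitem[MB]{MB} L. Moret-Bailly, {\em Pinceaux de vari\'et\'es
ab\'eliennes}, Ast\'erisque 129 (1985)

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty, F. Kirwan, {\em Geometric
invariant theory}, 3rd ed., Springer-Verlag (1994)

\bibitem[O]{O} T. Oda, {\em The first de Rham cohomology group and
Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969)

\bibitem[P]{P} A. Petrov, {\em Non-decomposability of the de Rham complex
and non-semisimplicity of the Sen operator}, arXiv:2302.11389

\bibitem[R]{R} M. Raynaud, {\em Contre-exemple au ``vanishing theorem'' en
caract\'eristique $p>0$}, C. P. Ramanujam, a tribute, Springer-Verlag
(1978)

\bibitem[RX]{RX} D. Reduzzi, L. Xiao, {\em Partial Hasse invariants on
splitting models of Hilbert modular varieties}, Ann. Sci. \'Ecole Norm.
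Sup. 50 (2017)

\bibitem[T]{T} B. Totaro, {\em The failure of Kodaira vanishing for Fano
varieties, and terminal singularities that are not Cohen-Macaulay},
J. Algebraic Geom. 28 (2019)

\end{thebibliography}
\end{document}
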